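\documentclass[reqno,12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}


\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\lcm}{lcm}

\title{Twisted signatures and linear bounds for the four-genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract} We prove that, up to torsion, every obstruction to sliceness coming from Casson-Gordon signatures is a linear lower bound for the topological four-genus. The bound is uniform on each finitely generated subgroup of the concordance group. It follows that the stable four-genus is a norm on the span of all algebraic knots, and on large families of positive braid cables, including the directions in which all Levine-Tristram signatures cancel.
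\end{abstract}

\maketitle

\section{Introduction}

The signature of a positive braid knot is comparable to its genus. This theorem of Feller~\cite{F} refines Rudolph's positivity theorem~\cite{R2}. Greene and Liechti raised the slope to $\frac14$~\cite{GL}, and Baader obtained linear bounds for the Levine-Tristram signatures $\sigma_\omega$~\cite{B}. A main motivation for these results is the topological four-genus~$g_4$: they show that sums of positive braid knots are linearly far from being slice. For differences of positive braid knots, the method can fail completely. Livingston and Melvin~\cite{LM} found linear combinations of algebraic knots, that is, of knots of plane curve singularities, which are algebraically slice. An example is
$$T(2,3;2,13) \,\#\, T(2,15) \,\#\, {-T(2,3;2,15)} \,\#\, {-T(2,13)}.$$
Whether the four-genus still grows linearly in such directions is a case of a question of Livingston~\cite{Lv}: can the stable four-genus
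$$g_{st}(K)=\lim_{n\to\infty} \frac{g_4(nK)}{n}$$
vanish on a knot of infinite concordance order?

In this paper, we restore linear bounds by means of twisted signatures. Let $k$ be a prime power, $r$ a prime, and $H$ the $r$-primary part of the first homology of the $k$-fold branched cover $\Sigma_k(K)$. This group carries a linking form $\lambda$ and a deck transformation~$t$. To a character $\chi$ of $H$ and a number $z\in S^1\setminus\bar\Q$, Casson and Gordon~\cite{CG} assign a signature $\sigma_z(K,\chi)\in\Q$. We say that $K$ has \emph{vanishing Casson-Gordon signatures} if, for all $k$ and $r$, there is a $t$-invariant subgroup $L=L^\perp\subset H$, called a metaboliser, such that $\sigma_z(K,\chi)=0$ for all $z$ and all $\chi$ trivial on~$L$. Slice knots have this property. Because of the unknown metaboliser, the condition looks neither additive nor quantitative. We show that it is both.

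Given knots $K_1,\ldots,K_m$ and $n\in\Z^m$, write $J(n)=n_1K_1\#\cdots\# n_mK_m$.

\begin{theorem}
\label{linear}
Let $K_1,\ldots,K_m$ be arbitrary knots, and let $Z$ be the set of all $n\in\Z^m$ such that $8J(n)$ has vanishing Casson-Gordon signatures. Then $Z$ is a direct summand of $\Z^m$, and there is a constant $c>0$ with
$$g_4(J(n))\geq c\cdot \dist(n,Z) \quad\text{for all } n\in\Z^m.$$
\end{theorem}

We then show that $Z=0$ for two large classes of knots. Write $C_{p,q}$ for the cable of a knot $C$ with winding number $p\geq 2$, and $g(C)$ for the Seifert genus. An \emph{L-space iterated torus knot} is a torus knot $T(p,q)$ with $2\leq p<q$ or, recursively, a cable $C_{p,q}$ of such a knot with $q>p(2g(C)-1)$. By Hedden and Hom~\cite{He,Ho}, these are the non-trivial iterated torus knots with a positive L-space surgery. They include all non-trivial algebraic knots.

\begin{theorem}
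\label{cables}
Suppose that the knots $K_1,\ldots,K_m$ are
\begin{enumerate}
\item[(a)] pairwise distinct L-space iterated torus knots, or
\item[(b)] cables $(C_i)_{p_i,q_i}$ of non-trivial knots, with $q_i>8p_ig(C_i)$ prime, no two of which have the same $p_i$, the same $q_i$, and companions with the same signature function on $S^1\setminus\bar\Q$.
\end{enumerate}
Then there is a constant $c>0$ such that, for all $n\in\Z^m$,
$$g_4(n_1K_1\#\cdots\# n_mK_m)\geq c\,(|n_1|+\cdots+|n_m|).$$
\end{theorem}

If the companions in (b) are positive braid knots, then so are the cables: a positive braid knot $C$ has a positive braid diagram with at most $4g(C)$ crossings, and $C_{p,q}$ is visibly a positive braid once $q/p$ exceeds that number. The following consequence of the two theorems is immediate.

\begin{corollary}
If a knot $K$ satisfies $g_{st}(K)=0$, then $8K$ has vanishing Casson-Gordon signatures. The stable four-genus is a norm on the real span of the L-space iterated torus knots, in particular on that of the algebraic knots.
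\end{corollary}

Casson-Gordon signatures were turned into genus bounds by Gilmer~\cite{Gi}. His method gave positive stable genus for particular knots in work of Livingston~\cite{Lv} and of Iltgen~\cite{I}, who treated twist knots. Marchwicka and Politarczyk~\cite{MP} applied it to particular combinations of algebraic knots. The weaker inequality $g_4(J(n))\geq 1$ for $n\neq 0$ is linear independence, about which Rudolph asked for algebraic knots~\cite{R1}, and Abe and Tagami for L-space knots~\cite{AT}. Litherland proved independence for torus knots~\cite{Li1}. Hedden, Kirk and Livingston~\cite{HKL} proved it for a family of $2$-cables containing the example above. Conway, Kim and Politarczyk~\cite{CKP} proved it for the knots $T(p,q_1;\ldots;p,q_l)$ with $p$ a fixed prime power and $q_l$ a prime not dividing the other~$q_i$. Independence alone says nothing about the growth of $g_4$, which is our subject.

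The idea of the proof is to take the Fourier transform of $\sigma_z(K,\chi)$ in the variable~$\chi$. This puts weights on the elements of $H$, and a surface of small genus forces almost all of them to cancel in pairs. The cancellation comes from Riesz products, as in the theory of Sidon sets~\cite{Ru}. The pairing is in the spirit of the proof of MacWilliams' theorem on codes by Ward and Wood~\cite{WW}, and of the graph metabolisers in~\cite{CKP}. For Theorem~\ref{cables}, we also transform the variable~$z$. Our constants depend on the knots $K_i$. Livingston's question remains open for knots that Casson-Gordon signatures do not detect, and hyperbolic positive braids enter Theorem~\ref{cables} only as companions.

\section{Casson-Gordon and the four-genus}

Let $Y$ be a closed oriented 3-manifold with a homomorphism $\deg\colon H_1(Y)\to\Z$ and a character $\chi\colon H_1(Y)\to S^1$ of finite order. Some number $j\geq1$ of copies of $Y$ bounds a compact oriented 4-manifold $X$ over which $\deg$ and $\chi$ extend, the latter with finite order. The signature defect
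$$\frac1j\left(\sign(X;\chi\cdot z^{\deg})-\sign(X)\right)$$
does not depend on $X$, which may be a topological manifold~\cite{APS,CG,FNOP}. As a function of $z\in S^1$, it is bounded, and locally constant outside a finite set of algebraic numbers.

For a knot $K$, let $M_k(K)$ be the $k$-fold cyclic cover of the zero surgery. Then $H_1(M_k(K))=H_1(\Sigma_k(K))\oplus\Z$, where the lifted meridian generates the second summand. Let $\deg$ be the projection to that summand, and let $\chi$ be a character of the first. The resulting defect is $\sigma_z(K,\chi)$. It is unchanged when $\chi$ is composed with~$t$. For $k=1$, it is the Levine-Tristram signature $\sigma_z(K)$; we choose the overall sign so that the positive trefoil has signature~$2$. For $z\notin\bar\Q$, we have~\cite{Li2}
\begin{equation}
\label{additive}
\begin{split}
\sigma_z(K\#K',\chi\oplus\chi')&=\sigma_z(K,\chi)+\sigma_z(K',\chi'),\\
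\sigma_z(-K,\chi)&=-\sigma_z(K,\chi).
\end{split}
\end{equation}

For a subgroup $N$ of a finite abelian $r$-group with a linking form, let $\rk(N)$ be the minimal number of generators of $N/(N\cap N^\perp)$. Thus $N$ is isotropic if and only if $\rk(N)=0$. A subquotient of a finite abelian group needs no more generators than the group, so $\rk$ is monotone under inclusion. Adjoining $s$ elements to $N$ raises $\rk(N)$ by at most $2s$, since it adds $s$ generators, and the part of $N\cap N^\perp$ orthogonal to them has a quotient with at most $s$ generators.

The following is a version of Gilmer's bound~\cite{Gi}. We include the proof, since we need it for all $k$ and $z$.

\begin{proposition}
\label{gilmer}
Let $J$ be a knot with $g_4(J)=g$, let $k$ be a prime power, and let $H$ be the $r$-primary part of $H_1(\Sigma_k(J))$. There is an invariant subgroup $N\subset H$ with $\rk(N)\leq 2kg$, such that
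$$|\sigma_z(J,\chi)|\leq 4kg$$
for all $z\in S^1\setminus\bar\Q$ and all characters $\chi$ of $H$ that are trivial on $N$.
\end{proposition}

\begin{proof}
Let $S\subset B^4$ be a locally flat surface of genus $g$ bounded by $J$, and let $V$ be the $k$-fold cyclic cover of $B^4$ branched along $S$. It is well known that $b_2(V)=2g(k-1)$. Let $N$ be the kernel of $H\to H_1(V)$. Elements of $N$ are boundaries of classes in $H_2(V,\partial V)$. Their linking number is, up to sign and modulo $\Z$, the rational intersection number of these classes. Torsion classes therefore contribute only to the radical, and $\rk(N)\leq b_2(V)$.

A character $\chi$ of $H/N$ extends to a character of $H_1(V)$ whose order is a power of $r$; if $\chi=1$, we take the trivial extension. The extension is trivial on all curves in the branch surface. Indeed, such curves are $t$-invariant, hence killed by $k$ in $H_1(V)$ by the transfer, and $\chi\neq 1$ is only possible when $r\nmid k$.

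Frame the normal bundle of $S$ so that all curves on $S$ have null-homologous push-offs in the exterior. Glue the product of a genus $g$ handlebody with $S^1$ to the exterior, along $S\times S^1$. The result is a manifold $X$ bounded by the zero surgery of $J$, with $H_1(X)=\Z$, $H_3(X)=0$ and Euler characteristic $2g$. Hence $H_2(X)$ has dimension $2g$ over every field. By the previous paragraph, $\chi$ extends over the $k$-fold cyclic cover $X_k$, so we may compute $\sigma_z(J,\chi)$ with $X_k$.

Let $\ell$ be the prime dividing $k$. The module $\F_\ell[\Z/k]$ has a filtration with $k$ trivial quotients, so $b_2(X_k)\leq 2kg$. The twisted chain complex of $X_k$ comes from a finite free complex over $\Z[\zeta][z^{\pm1}]$, where $\zeta$ is a root of unity of $r$-power order. Reducing modulo the prime ideal $(r,\zeta-1)$ gives the chain complex of the infinite cyclic cover $\widetilde X$ over $\F_r$. Ranks of matrices can only drop under reduction. Therefore $\dim H_2(X_k;\chi\cdot z^{\deg})$ is at most $k$ times the rank of $H_2(\widetilde X;\F_r)$ over $\F_r[t^{\pm1}]$. Setting $t=1$ shows that this rank is at most $2g$. Both signatures in the definition of $\sigma_z(J,\chi)$ are thus bounded by $2kg$ in absolute value.
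\end{proof}

\section{Riesz products and weighted linking forms}

In this section we prove Theorem~\ref{linear}. Fix a prime $r$ and an integer $l\geq1$. A \emph{weighted form} is a finite abelian $r$-group $H$ with an automorphism $t$, a non-singular invariant symmetric form $\lambda\colon H\times H\to\Q/\Z$, and an invariant function $f$ from the characters of $H$ to $\R^l$, with $f(1)=0$. There are unique \emph{weights} $w(x)\in\C^l$ such that
$$f(\chi)=\sum_{x\in H\setminus\{0\}} w(x)(\chi(x)-1).$$
We call $x\neq0$ \emph{marked} if $w(x)\neq0$. The negative $-H$ is obtained by changing the signs of $\lambda$ and $f$. On an orthogonal sum $H\oplus H'$, we use the function $f(\chi)+f'(\chi')$. Its marked elements are those of $H$ and those of $H'$, with the same weights.

For a subgroup $N\subset H$ and a non-zero coset $y\in H/N$, put $w_N(y)=\sum_{x\in y}w(x)$. These are the weights of the restriction of $f$ to the characters of $H/N$. We call $N$ \emph{balanced} if $w_N=0$, that is, if this restriction vanishes. The form $H$ is \emph{null} if it has a balanced invariant metaboliser. Finally, let $\gamma(H)$ be the least number for which some invariant subgroup $N$ satisfies
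$$\rk(N)\leq\gamma(H),\qquad \|f(\chi)\|_\infty\leq\gamma(H)\ \text{ for all $\chi$ trivial on $N$}.$$
Null forms have $\gamma=0$.

An invariant isotropic subgroup $U\subset H$ is \emph{reducing} if $w_U$ is supported in $U^\perp/U$. In that case $H'=U^\perp/U$, with the weights $w_U$, is a weighted form, called a \emph{reduction} of $H$. A reducing subgroup of a summand is reducing for the whole sum. In particular, discarding a null summand is a reduction.

\begin{lemma}
\label{reduction}
If $H'$ is a reduction of $H$, then $\gamma(H')\leq\gamma(H)$. If $H'$ is null, then so is $H$.
\end{lemma}

\begin{proof}
Let $N$ realise $\gamma(H)$, and let $N'$ be the image of $N\cap U^\perp$ in $H'$. Then $\rk(N')\leq\rk(N)$. The group $H'/N'$ embeds in $H/(N+U)$, so each of its characters $\chi'$ extends to a character $\chi$ of $H/(N+U)$. Since $w_U$ is supported in $H'$, we have $f'(\chi')=f(\chi)$. This proves the first claim. For the second, the preimage in $U^\perp$ of a balanced invariant metaboliser of $H'$ is a balanced invariant metaboliser of $H$.
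\end{proof}

Call $H$ \emph{reduced} if it has no non-zero reducing subgroup. Consider the graph on the marked elements in which $x$ and $y$ are adjacent if $\lambda(x,y)\neq0$ or $y=t^{\pm1}x$. A non-zero form is \emph{simple} if it is reduced, it is generated by its marked elements, and this graph is connected.

\begin{lemma}
\label{decomposition}
Every reduced form is a sum of simple forms and a form $T$ with $f=0$. The form $8T$ is null, and so is $E\oplus-E$, for every form $E$.
\end{lemma}

\begin{proof}
Let $S$ be the span of the marked elements. The subgroup $S\cap S^\perp$ is reducing, hence zero. Thus $H=S\oplus T$ with $T=S^\perp$. The spans of the components of the graph are invariant and mutually orthogonal. As $\lambda$ is non-singular on $S$, they decompose $S$ into a sum of weighted forms. These are reduced, hence simple.

Write $-1$ as a sum of four squares modulo $|T|$. The corresponding quaternion matrix $Q$ satisfies $Q^{\mathsf T}Q\equiv-I$, so the graph of $Q\colon T^4\to T^4$ is an invariant metaboliser of $8T$. For $E\oplus -E$, take the diagonal.
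\end{proof}

The heart of the argument is the fact that nothing else cancels, not even approximately.

\begin{proposition}
\label{rigidity}
Let $\mathcal E$ be a finite set of simple forms, such that $E\not\cong-E'$ for all $E,E'\in\mathcal E$, equal or not. There is a constant $c>0$ such that every sum $H=E_1\oplus\cdots\oplus E_n$ of members of $\mathcal E$, with repetitions allowed, satisfies $\gamma(H)\geq cn$.
\end{proposition}

We first treat balanced subgroups. Let $h$ be the maximal order of a member of $\mathcal E$, and put $A=3(1+h)(1+2h)$.

\begin{lemma}
\label{matching}
In the situation of Proposition~\ref{rigidity}, every balanced invariant subgroup $N\subset H$ satisfies $\rk(N)\geq n/A$.
\end{lemma}

\begin{proof}
Let $\pi_i\colon E_i\to H/N$ be the projection. We say that the index $i$ \emph{meets} a non-zero class $y\in H/N$ if the weights of the elements of $\pi_i^{-1}(y)$ have non-zero sum. Each index meets at most $h$ classes. Since $N$ is balanced, no class is met by exactly one index.

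Call an element of $N$ \emph{short} if it is supported on at most two of the summands $E_i$. A \emph{violation} is a pair of short elements with non-zero linking number; it involves at most three indices. Choose a maximal family of violations involving pairwise disjoint sets of indices. They span independent, mutually orthogonal, non-isotropic subgroups of $N$, so there are at most $\rk(N)$ of them. Let $B$ be the set of indices involved. Then $|B|\leq3\rk(N)$, and
\begin{equation}
\label{short}
\text{any two short elements supported outside $B$ are orthogonal.}
\end{equation}
Let $B'$ consist of $B$ and all indices $i\notin B$ that meet a class met by no other index outside $B$. Such a class is met by an index in $B$, so $|B'|\leq(1+h)|B|$. We establish two properties of an index $i\notin B'$.

\smallskip
\emph{The map $\pi_i$ is injective.} Its kernel $U=N\cap E_i$ is invariant, and isotropic by~\eqref{short}. Suppose that $x\in E_i\setminus U$ and $w_U(x+U)\neq0$. Then $i$ meets $\pi_i(x)$, and so does another index $j\notin B$. This gives a short element $x-x'$ with $x'\in E_j$. By~\eqref{short} it is orthogonal to $U$, so $x\in U^\perp$. Hence $U$ is reducing for $E_i$, and $U=0$. In particular, the classes met by $i$ are exactly the images of the marked elements of $E_i$.

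\smallskip
\emph{There is an index $j(i)\notin B\cup\{i\}$ that meets all the classes met by $i$, and no further index outside $B$ meets any of them.} Let $x,y\in E_i$ be marked, and let $j,j'\notin B\cup\{i\}$ meet $\pi_i(x)$ and $\pi_i(y)$, respectively. We obtain short elements $x-x'$ and $y-y'$, with $x'\in E_j$ and $y'\in E_{j'}$. If $j\neq j'$, then~\eqref{short} gives $\lambda(x,y)=0$. Every marked $x$ links some marked $y$ non-trivially, because marked elements generate $E_i$. Therefore $x$ determines $j$ uniquely, and $j$ is the same for $x$ and $y$ whenever $\lambda(x,y)\neq0$. It is the same for $x$ and $tx$, since $N$ is invariant. The claim follows from the connectedness of the graph.

\smallskip
By the second property, at most $2h|B'|$ indices outside $B'$ meet a class that is also met by an index in $B'$. Suppose that $\rk(N)<n/A$. Then $n>(1+2h)|B'|$, so there is an index $i\notin B'$ none of whose classes is met by $B'$. Its partner $j=j(i)$ lies outside $B'$, and $j(j)=i$. Hence $i$ and $j$ meet the same classes, and no other index meets them. It follows that $\phi=\pi_j^{-1}\pi_i\colon E_i\to E_j$ is an equivariant isomorphism matching the marked elements. Since $N$ is balanced, $w(\phi x)=-w(x)$. All the elements $x-\phi x$ are short, so $\lambda(\phi x,\phi y)=-\lambda(x,y)$ by~\eqref{short}. Thus $E_j\cong-E_i$, a contradiction.
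\end{proof}

To pass from small values of $f$ to exact cancellation, we use the following estimate.

\begin{lemma}
\label{riesz}
Let $G$ be a finite abelian $r$-group, and let $F(\chi)=\sum_{y\in G}\nu(y)\chi(y)$ be a real-valued function on its characters. Let $a>0$ and $0<\delta\leq1$. The subgroup $Y$ spanned by all $y\neq0$ with $|\nu(y)|\geq a$ is generated by $s$ elements, where
$$\delta as\leq 2\max|F|+\delta^2\sum_{y\neq0}|\nu(y)|.$$
\end{lemma}

\begin{proof}
Among the given generators, choose $y_1,\ldots,y_s$ forming a basis of $Y/rY$. They generate $Y$. Put $u_j=\nu(y_j)/|\nu(y_j)|$ and
$$P(\chi)=\prod_{j=1}^s\bigl(1+\delta\operatorname{Re}(u_j\chi(y_j))\bigr)\geq0.$$
Expand $P$ as a sum over the subsets $I\subset\{1,\ldots,s\}$. The term of $I$ is a linear combination of the functions $\chi\mapsto\chi(y)$, where $y$ is of the form $\sum_{j\in I}\pm y_j$, and the absolute values of its coefficients add up to at most $\delta^{|I|}$. Reduction modulo $rY$ shows that $y$ determines $I$, and that $y=0$ only occurs for $I=\emptyset$.

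Consequently $P$ has mean one, so the means of $FP$ and of $F$ differ by at most $2\max|F|$. In this difference, the set $I=\{j\}$ contributes $\delta|\nu(y_j)|\geq\delta a$, because $\nu(-y_j)=\overline{\nu(y_j)}$. All sets with $|I|\geq2$ together contribute at most $\delta^2\sum_{y\neq0}|\nu(y)|$ in absolute value.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{rigidity}]
Let $N_0$ realise $\gamma=\gamma(H)$, and put $\nu=w_{N_0}$. There are at most $hn$ marked elements in $H$. Hence at most $n/8A$ cosets of $N_0$ contain more than $8hA$ marked elements. For every other non-zero coset $y$, the vector $\nu(y)$ lies in a finite set that depends only on $\mathcal E$. So there is $a>0$, depending only on $\mathcal E$, such that $\nu(y)=0$ or $\|\nu(y)\|_\infty\geq a$ for these cosets.

Let $b$ bound the norms $\|w(x)\|_\infty$ in $\mathcal E$, and apply Lemma~\ref{riesz} to each of the $l$ coordinates of $f$, on the characters of $H/N_0$. We find that the subgroup $Y\subset H/N_0$ spanned by the support of $\nu$ is generated by at most
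$$s=\frac{n}{8A}+l\left(\frac{2\gamma}{\delta a}+\frac{\delta bhn}{a}\right)$$
elements. Fix $\delta$ so small that $l\delta bh/a\leq1/8A$. The preimage $N$ of $Y$ in $H$ is invariant and balanced. By Lemma~\ref{matching},
$$\frac nA\leq\rk(N)\leq\gamma+2s\leq\frac{n}{2A}+\left(1+\frac{4l}{\delta a}\right)\gamma .$$
This is the required bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{linear}]First fix $k$ and $r$. The finitely many functions $z\mapsto\sigma_z(K_i,\chi)$ are constant on the arcs complementary to one finite set of algebraic numbers. Choose transcendental points $z_1,\ldots,z_l$, one in each arc. For $J=J(n)$, let $H(J)$ be the $r$-primary part of $H_1(\Sigma_k(J))$, weighted by
$$f(\chi)=\bigl(\sigma_{z_j}(J,\chi)-\sigma_{z_j}(J,1)\bigr)_{1\leq j\leq l}.$$
By~\eqref{additive}, $H(J(n))=\bigoplus_i n_iH(K_i)$, where a negative multiple stands for copies of the negative. By Proposition~\ref{gilmer}, $\gamma(H(J))\leq8kg_4(J)$.

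Reduce each $H(K_i)$ repeatedly until it is reduced, and decompose the result by Lemma~\ref{decomposition}. Among the simple summands $E$ with $E\not\cong-E$, choose one representative from each pair $\{E,-E\}$ of isomorphism types, and call these $E_1,\ldots,E_s$. Let $e_a\colon\Z^m\to\Z$ be the homomorphism whose value on the $i$-th basis vector is the multiplicity of $E_a$, minus that of $-E_a$, in the chosen decomposition for $K_i$. After discarding null summands, we see that $H(8J(n))$ is carried to
$$\bigoplus_{a=1}^s 8e_a(n)E_a$$
by a sequence of reductions. We apply Lemma~\ref{reduction}, and Proposition~\ref{rigidity} for each of the finitely many sign patterns of the numbers $e_a(n)$. This yields a constant $c'>0$ with
\begin{equation}
\label{ea}
c'\sum_a|e_a(n)|\leq\gamma(H(8J(n)))\leq64k\,g_4(J(n)).
\end{equation}
Moreover, $H(8J(n))$ is null if and only if all $e_a(n)$ vanish. One implication is Lemma~\ref{reduction}, and the other is the first inequality in~\eqref{ea}.

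Let $\varphi_{k,r}\colon\Z^m\to\Q^{s+l}$ be the homomorphism with coordinates $e_a(n)$ and $\sigma_{z_j}(J(n),1)$. By~\eqref{ea} and Proposition~\ref{gilmer}, it is bounded by a constant times $g_4(J(n))$. It vanishes at $n$ exactly when $8J(n)$ satisfies the Casson-Gordon condition for the pair $(k,r)$. Thus $Z$ is the intersection of the kernels of all the $\varphi_{k,r}$. These kernels are direct summands of $\Z^m$, so $Z$ is a direct summand and is already the intersection of finitely many of them. The corresponding maps combine to a rational linear map $\varphi$ that is injective on a complement of $Z$. Hence $\dist(n,Z)$ is at most a constant times $\|\varphi(n)\|$, and therefore at most a constant times $g_4(J(n))$.
\end{proof}

\section{Fixed points and cables}

To prove Theorem~\ref{cables}, we compute Fourier coefficients of the twisted signature function of a cable. In the untwisted case, closely related cotangent formulas are classical; compare~\cite{BO}. Put $\ct(x)=\cot(\pi x)$ for $x\notin\Z$, and $\ct(x)=0$ for $x\in\Z$. Let $k$ be a prime or one. For a positive multiple $v$ of $k$, define
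$$\Theta_K(\chi,v)=\frac{\pi v}{k}\int_{S^1}\sigma_z(K,\chi)\,z^{-v/k}\,dz,$$
where $dz$ is the invariant probability measure. For $k=1$, we denote this number by $S_K(v)$. If the Levine-Tristram signature jumps by $2n_\omega$ at $\omega$, then integration by parts gives
\begin{equation}
\label{jumps}
\sqrt{-1}\,S_K(v)=\sum_{\omega\in S^1}n_\omega\,\omega^{-v},\qquad n_\omega\in\Z,\qquad\sum_\omega|n_\omega|\leq2g(K).
\end{equation}
The last inequality holds because $|n_\omega|$ is at most the multiplicity of $\omega$ as a zero of the Alexander polynomial.

The zero surgery of $T=T(p,q)$ is the mapping torus of the map
$$\psi(a,b)=(e^{2\pi i/p}a,\,e^{2\pi i/q}b)$$
on the smooth compactification $F$ of the curve $a^p+b^q=1$. If $pq\mid v$, then $\psi^v$ is the identity. Otherwise its fixed points are:
\begin{enumerate}
\item the point at infinity, with rotation angle $-2\pi v/pq$;
\item if $p\mid v$, the $p$ points with $b=0$, with rotation angle $2\pi v/q$;
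\item if $q\mid v$, the $q$ points with $a=0$, with rotation angle $2\pi v/p$.
\end{enumerate}
The flow line through infinity is a meridian of $T$. The flow line through the points with $b=0$ is the \emph{axis}, whose complement is the solid torus used to form cables $C_{p,q}$.

\begin{lemma}
\label{torus}
For an isolated fixed point $y$ of $\psi^v$, let $\theta_y$ be its rotation angle, and let $o_y\subset M_k(T)$ be the closed flow line of degree $v/k$ through $y$. Then
$$\Theta_T(\chi,v)=\sum_y\chi(o_y)\cot(\theta_y/2).$$
\end{lemma}

\begin{proof}
Let $R$ be a multiple of $pq$ times the order of $\chi$. The cover of $M_k(T)$ defined by $(\chi,\deg\bmod R)$ is a product $\widetilde F\times S^1$, with $\widetilde F$ a finite cover of $F$. Its abelian deck group $\Gamma$ acts diagonally on $\widetilde F\times D^2$, an element of degree $j$ rotating the disc by $2\pi j/R$. The intersection form of this 4-manifold vanishes, and fixed surfaces have trivial normal bundle. An isolated fixed point $y$ of $\psi^{kj}$ has $|\Gamma|/R$ lifts to $\widetilde F\times\{0\}$, all fixed by the class of $o_y$ in $\Gamma$. The $G$-signature theorem expresses the signature defect of the boundary quotient as an average over $\Gamma$ of fixed point terms~\cite[Section~2]{APS}. For $z^R=1$, it gives
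$$\sigma_z(T,\chi)=\pm\frac1R\sum_{j=1}^{R-1}\cot\Bigl(\frac{\pi j}{R}\Bigr)\sum_{y}\bigl(\chi(o_y)z^j-1\bigr)\cot(\theta_y/2),$$
where $y$ runs over the isolated fixed points of $\psi^{kj}$, and the sign is universal. Multiply by $z^{-v/k}$, average over the $R$-th roots of unity, and let $R\to\infty$. The left side becomes the Fourier coefficient, and $\frac1R\cot(\frac{\pi v}{kR})$ tends to $\frac{k}{\pi v}$. The sign is determined by the trefoil, for which $S_T(1)=-\sqrt3=\cot(-\pi/6)$.
\end{proof}

For a cable $K=C_{p,q}$ of an arbitrary knot $C$, possibly trivial, put
$$W_K(u)=\ct(pu/q)+S_C(u).$$
We write $[\,\cdot\,]$ for the indicator of a condition.

\begin{proposition}
\label{formula}
Let $K=C_{p,q}$ with $2\leq p<q$. Then
\begin{equation}
\label{recursion}
S_K(v)=-\ct(v/pq)+[p\mid v]\,p\,W_K(v/p)+[q\mid v]\,q\ct(v/p).
\end{equation}
Let $k\neq r$ be primes, and let $\chi$ be a character of the $r$-primary part $H$ of $H_1(\Sigma_k(K))$.
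\begin{enumerate}
\item[(i)] If $v<p$, then $\Theta_K(\chi,v)$ does not depend on $\chi$.
\item[(ii)] If $k\mid p$, then $H$ and its linking form are the same as for $T(p,q)$. The class $x\in H$ of a lift of the axis generates $H$ as a module, and $H\cong\Z[t]/(d,1+t+\cdots+t^{k-1})$, where $d$ is the largest power of $r$ dividing $q$. For all $u\geq1$,
$$\Theta_K(\chi,pu)-\Theta_K(1,pu)=W_K(u)\sum_{j=0}^{p-1}\bigl(\chi(t^jx)^u-1\bigr).$$
\end{enumerate}
\end{proposition}

\begin{proof}
We use Litherland's satellite formula~\cite{Li1,Li2} in the following form, for $T=T(p,q)$ and $z\notin\bar\Q$. If $k\mid p$, which includes the case $k=1$, then $\Sigma_k(K)$ arises from $\Sigma_k(T)$ by replacing neighbourhoods of the $k$ lifts of the axis by copies of the exterior of $C$. This changes neither the homology nor the linking form, and
$$\sigma_z(K,\chi)=\sigma_z(T,\chi)+\sum_{j=0}^{k-1}\sigma_{\chi(t^jx)z^{p/k}}(C).$$
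If $k\nmid p$, then $H_1(\Sigma_k(K))=H_1(\Sigma_k(T))\oplus H_1(\Sigma_k(C))$, and $\sigma_z(K,\chi)$ is the sum of $\sigma_z(T,\chi)$ and a function of $z^p$.

In both cases, the companion contributes to $\Theta_K(\chi,v)$ only if $p\mid v$. If $k\mid p$ and $v=pu$, it contributes $S_C(u)\sum_{j=0}^{p-1}\chi(t^jx)^u$. Lemma~\ref{torus} and the list of fixed points now give~\eqref{recursion} and the formula in~(ii). They also give~(i): for $v<p$, the only fixed point is at infinity, and $\chi$ is trivial on the lifted meridian.

It remains to identify $H$. The group of $T$ is $\langle\alpha,\beta\mid\alpha^p=\beta^q\rangle$, where $\beta$ is the axis. Killing all conjugates of $\beta$ leaves $\Z/p$, generated by the meridian. Hence the lifts of the axis generate $H_1(\Sigma_k(T))$. By the transfer, $1+t+\cdots+t^{k-1}$ annihilates this group, so $t$ fixes no non-zero element of $H$. As $\beta^q$ is central, we get $qx=0$. Thus $H$ is a quotient of the stated module. For a non-trivial $k$-th root of unity $\zeta$, the Alexander polynomial of $T$ takes the value $q(\zeta-1)/(\zeta^q-1)$. So $H_1(\Sigma_k(T))$ has order $q^{k-1}$, and $H$ has order $d^{k-1}$, as required.
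\end{proof}

Next, we collect some facts on L-space iterated torus knots. We regard $T(p,q)$, with $p<q$, as a cable of the unknot. Let $P(K)$ be the product of all the winding numbers used to build $K$, with $P=1$ for the unknot.

\begin{lemma}
\label{lspace}
Let $K=C_{p,q}$ be an L-space iterated torus knot.
\begin{enumerate}
\item[(i)] $W_K(1)\neq0$.
\item[(ii)] There is a prime $r$ whose largest power $d$ dividing $q$ satisfies $d>2$ and $d\nmid P(C)$.
\item[(iii)] Let each of $D,D'$ be an L-space iterated torus knot or the unknot. If $S_D(u)=S_{D'}(u)$ for all divisors $u$ of $P(D)$, then $D=D'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By~\eqref{recursion}, $W_K(1)$ equals $\ct(p/q)$ if $C$ is trivial, and $\ct(p/q)-\ct(1/p'q')$ if $C$ is a $(p',q')$-cable. Since $0<p/q<1$ and $p\nmid q$, neither vanishes.

(ii) It suffices to show $q>\lcm(2,P(C))$. This is clear if $C$ is the unknot or the trefoil, as $q>p\geq2$. In all other cases $2g(C)>P(C)$, by induction from the formula $2g(D_{p',q'})=2p'g(D)+(p'-1)(q'-1)$. Hence $q>2(2g(C)-1)\geq2P(C)$.

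(iii) We argue by induction on the number of cablings in $D$. The value $S(1)$ is zero for the unknot, and $-\ct(1/ab)<0$ for an $(a,b)$-cable. So either both knots are trivial, or $D=E_{a,b}$ and $D'=E'_{a',b'}$ with $ab=a'b'$, $a<b$ and $a'<b'$. Consider the second case, and add $\ct(u/ab)$ to both $S_D(u)$ and $S_{D'}(u)$. By~\eqref{recursion} and~(i), the first function becomes zero for $u<a$ and non-zero at $u=a$. The second becomes zero unless $a'\mid u$ or $b'\mid u$, and non-zero at $u=a'$. Comparing at $u=a$ gives $a'\mid a$ or $b'\mid a$. The latter would imply $a'b'<a^2<ab$. So $a'$ divides $P(D)$, and comparing at $u=a'$ gives $a'\geq a$. Hence $(a',b')=(a,b)$. Now~\eqref{recursion} at $v=au$ shows $S_E(u)=S_{E'}(u)$ for all divisors $u$ of $P(E)$, so $E=E'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cables}]
By Theorem~\ref{linear}, it suffices to show $Z=0$. Suppose that $n\neq0$ and that $8J(n)$ has vanishing Casson-Gordon signatures. Relabel the summands, with repetitions, so that
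$$8J(n)=\varepsilon_0K_0\#\varepsilon_1K_1\#\cdots,\qquad \varepsilon_i=\pm1,\quad K_i=(C_i)_{p_i,q_i}.$$
Copies of the same knot carry the same sign. Abbreviate $W_{K_i}$ by $W_i$. We have $W_i(1)\neq0$ for all $i$. In case~(a), this is Lemma~\ref{lspace}. In case~(b), it follows from~\eqref{jumps} and $\ct(p_i/q_i)\geq q_i/4p_i>2g(C_i)$.

Let $p$ be the smallest of the $p_i$, and let $I$ be the set of indices with $p_i=p$. We may assume that $0\in I$, and that $q=q_0$ is the largest of the $q_i$ with $i\in I$. In case~(a), choose $r$ and $d$ for $K_0$ as in Lemma~\ref{lspace}. In case~(b), let $r=d=q$. Let $k$ be a prime factor of $p$. Denote by $H=\bigoplus H_i$ the $r$-primary part of $H_1(\Sigma_k(8J(n)))$, by $L$ an invariant metaboliser as in the Casson-Gordon condition, and by $x_i\in H_i$, for $i\in I$, the generator from Proposition~\ref{formula}.

\smallskip
\emph{Step 1: a partner for $K_0$.} Compare the Fourier coefficients at $v=p$ for a character $\chi$ of $H/L$ and for the trivial character. By Proposition~\ref{formula}, the summands outside $I$ drop out, and
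$$\sum_{i\in I}\varepsilon_iW_i(1)\sum_{j=0}^{p-1}\bigl(\chi(t^jx_i)-1\bigr)=0.$$
This holds for all such $\chi$, so the total coefficient of each non-zero class of $H/L$ vanishes. The class of $x_0$ is non-zero, since otherwise the isotropic subgroup $L$ would contain the non-singular summand $H_0\neq0$. As $W_0(1)\neq0$, some other index in $I$ must contribute to this class. After relabelling, and choosing the lift of the axis suitably, we have $1\in I$ and $x_0-x_1\in L$.

Let $D\subset L$ be the submodule generated by $x_0-x_1$. It is isotropic and projects onto both $H_0$ and $H_1$. An element of $D\cap H_0$ is thus orthogonal to $H_0$, hence zero, and likewise $D\cap H_1=0$. So $D$ is the graph of an isomorphism $H_0\to H_1$ that reverses the linking form. In particular, $d$ is also the largest power of $r$ dividing $q_1$.

For $y\in D$, the character $\chi=e^{2\pi i\lambda(y,\cdot)}$ is trivial on $L$ and on all $H_i$ with $i\neq0,1$, and it satisfies $\chi(t^jx_0)=\chi(t^jx_1)$ for all $j$. Choose $y$ so that $\chi(x_0)$ has order $d$. If $d\nmid u$, then $\sum_j(\chi(t^jx_0)^u-1)$ has negative real part. Comparing the Fourier coefficients at $v=pu$, we obtain
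\begin{equation}
\label{pair}
\varepsilon_0W_0(u)+\varepsilon_1W_1(u)=0\qquad\text{whenever } d\nmid u.
\end{equation}

\smallskip
\emph{Step 2: $q_1=q$ and $\varepsilon_1=-\varepsilon_0$.} With $\xi=e^{2\pi ip/q}$, we have the elementary identity
$$\sqrt{-1}\,\ct(pu/q)=\sum_{a=1}^{q-1}\Bigl(1-\frac{2a}{q}\Bigr)\xi^{au},$$
and similarly for $q_1$. Together with~\eqref{jumps}, this gives a finite expansion
$$\sqrt{-1}\,\bigl(\varepsilon_0W_0(u)+\varepsilon_1W_1(u)\bigr)=\sum_{\omega\in S^1}c_\omega\,\omega^u\qquad(u\geq1),$$
whose coefficients are unique. By~\eqref{pair}, the left side is unchanged under multiplication by $\eta^u$, for any $\eta$ with $\eta^d=1$. Hence
\begin{equation}
\label{periodic}
c_{\eta\omega}=c_\omega\qquad\text{whenever }\eta^d=1.
\end{equation}
Suppose that $q_1<q$, and put $e=q/d$. Then $e$ does not divide $q_1$, since it is prime to $d$ and exceeds $q_1/d$. The orders of $\xi$ and $\xi^{1+e}$ are divisible by $e$, so neither is a $q_1$-th root of unity. Modulo $\Z$, their coefficients are therefore $-2\varepsilon_0/q$ and $-2\varepsilon_0(1+e)/q$. These agree by~\eqref{periodic}, so $2/d\in\Z$. This contradicts $d>2$, and proves $q_1=q$.

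Now both $H_0$ and $H_1$ are copies of the $r$-primary part of $H_1(\Sigma_k(T(p,q)))$, with forms $\varepsilon_0\lambda_T$ and $\varepsilon_1\lambda_T$, where $\lambda_T$ is the linking form for $T(p,q)$. The elements $x_0,x_1$ are lifts of the axis, so they are related by a power of the isometry $t$. Since $D$ is isotropic, $(\varepsilon_0+\varepsilon_1)\lambda_T=0$. The form $\lambda_T$ is non-singular on a group of exponent $d>2$, so $\varepsilon_1=-\varepsilon_0$.

\smallskip
\emph{Step 3: the companions.} Equation~\eqref{pair} now says that $S_{C_0}(u)=S_{C_1}(u)$ whenever $d\nmid u$. In case~(a), this covers all divisors $u$ of $P(C_0)$, and Lemma~\ref{lspace} gives $C_0=C_1$. In case~(b), the cotangent terms cancel, so by~\eqref{jumps} at most $2g(C_0)+2g(C_1)<q$ of the coefficients $c_\omega$ are non-zero. By~\eqref{periodic}, with $d=q$, they all vanish. The signature functions of $C_0$ and $C_1$ thus have the same jumps, and they are equal, since both vanish near $1$.

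In either case, $K_0$ and $K_1$ are copies of the same member of the original list. They occur with opposite signs, which is a contradiction.
\end{proof}

\end{document}
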